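\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\diam}{diam}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\QQ}{\mathcal{Q}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Planar sponges]{Planar sponges can be squeezed into small squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve Guth's sponge problem in dimension two. Every open subset of $\R^2$ of area $A$ has a smooth embedding into a square of side $C\sqrt A$ that shortens no curve, where $C$ is a universal constant.
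\end{abstract}

\maketitle

\section{Introduction}

An open set of small volume may have huge diameter, and may even be dense in $\R^n$. It is nevertheless small in subtler ways: for instance, it can be swept out by cycles of small volume. Guth asked whether there is a simple reason for this, namely that the set can be squeezed into a small ball like a sponge. In this paper, we show that the answer is yes in the plane. The proof passes through a theorem about redrawing subgraphs of the square lattice, which also applies to circuit layouts.

We first recall the planar case of the width-volume inequality.

\begin{theorem}[Guth \cite{Gut07}]\label{width}
Every bounded open set $U\subset\R^2$ is swept out by a one-parameter family of relative $1$-cycles of length $\lesssim\area(U)^{1/2}$.
\end{theorem}

\begin{remark}
We write $a\lesssim b$ if $a\le Cb$ for a universal constant $C$, and $a\sim b$ if $a\lesssim b\lesssim a$.
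\end{remark}

A subset of a small square is swept out by short parallel segments. Such a sweepout can be pulled back by any map of the following kind.

\begin{definition}
A smooth embedding $f:U\to\R^n$ of an open set $U\subset\R^n$ is \emph{expanding} if $|Df(v)|\ge|v|$ for every tangent vector $v$.
\end{definition}

\begin{question}[The sponge problem, Guth \cite{Gut17}]\label{sponge}
Is there a constant $\varepsilon_n>0$ such that every open set in $\R^n$ of volume less than $\varepsilon_n$ has an expanding embedding into the unit ball?
\end{question}

We know of no earlier solution in any dimension $n\ge2$. Our main theorem settles the case $n=2$.

\begin{theorem}\label{main}
Every open set $U\subset\R^2$ of finite area has an expanding embedding into a square of side $\lesssim\area(U)^{1/2}$.
\end{theorem}

\begin{remark}
The bound is sharp up to the constant for every $U$, because expanding embeddings do not decrease area. The set $U$ may be unbounded and infinitely connected, and its boundary may have positive area. We do not answer Question \ref{sponge} for $n\ge3$; see Appendix \ref{higher}.
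\end{remark}

The difficulty comes from sets with holes at many scales.

\begin{example}
Perforate the unit square so that half of its area remains. Perforate the remainder in the same way with much smaller holes, and continue for $j$ rounds. The resulting set has area $2^{-j}$. A method that closes the holes one scale at a time, wasting a constant factor at each scale, reaches a square of side $C^j2^{-j/2}$. Theorem \ref{main} gives side $C2^{-j/2}$, however the holes are arranged.
\end{example}

\subsection{Lattice arguments and ideas in the proof of Theorem \ref{main}}

Our argument shares a step with Vasudevan's proof of an extrinsic systolic inequality for tori in $\R^3$ \cite{Vas25}. That proof has two steps. First, a cubical lattice is translated, by averaging, so that its skeleta meet the torus as little as the area allows. Second, this small intersection is turned into a filling of bounded multiplicity carried by the lattice. Averaging arguments of the first kind also appear in \cite{Gut07} and \cite{Par11}.

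We use the first step one dimension lower, and we use it to build an embedding. Let $U$ have density $\delta$ near a lattice cell of side $r$. After translating the walls of the cell, they meet $U$ in length $\lesssim\delta r$. We then regard $U$ as a collection of pieces joined by thin wires. The wires are routed along fillings of $0$-cycles of multiplicity one, that is, systems of disjoint lattice paths. They come from Menger's theorem.

The gain is a difference of exponents. If a piece is squeezed by a factor $\theta\ge\delta^{1/2}$, its wires occupy only a fraction $\delta/\theta\le\delta^{1/2}$ of the available width. So we may move the squeezed pieces rigidly and let the wires absorb all the distortion. Space that was wasted at a larger scale then becomes nearly empty, and can be squeezed out again. An induction on scales shows that the waste stays bounded.

To start the induction, we need to know that a sparse set can be squeezed at all. Here we borrow an idea of Alberti, Cs\"ornyei and Preiss \cite{ACP05}, who use the Erd\H{o}s--Szekeres argument to cover a planar set of small area by a few Lipschitz strips. Fischer and Kneuss \cite{FK19} used such strips to increase the Jacobian on a small set. Widening a strip gives room in only one direction. We fold the pieces in order to make use of that room.

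\subsection{Motivation from circuit layout}

The discrete form of Theorem \ref{main} says that a subgraph of the square lattice with $N$ vertices can be redrawn on the lattice, without crossings, in area $\lesssim N$. This is related to the thick embedding problems of Kolmogorov--Barzdin and Gromov--Guth \cite{GG12}, but it does not follow from general bounds for planar graphs. Leiserson's separator method \cite{Lei80} gives area $\lesssim N\log^2N$ and introduces crossings. Leighton \cite{Lei84} found planar graphs of bounded degree that need area $\gtrsim N\log N$ even if crossings are allowed. So it is essential that our graph already lies in the lattice. In Appendix \ref{layouts}, we deduce that the least area of a layout is always comparable to the least total length of its wires.

\section{A variant of Theorem \ref{main}}

This section states the discrete variant and derives Theorem \ref{main} from it. Squares and rectangles have sides parallel to the axes. Distances and balls are taken in the $\ell^\infty$ norm. For a square $Q$, we write $r_Q$ for its side and $\lambda Q$ for the concentric square of side $\lambda r_Q$.

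\begin{definition}
Let $\LL\subset\R^2$ be the unit square lattice, viewed as a graph with vertex set $\Z^2$. A \emph{lattice graph} is a finite subgraph $G\subset\LL$, and $|G|$ is its number of vertices. A \emph{redrawing} of $G$ is an orientation-preserving homeomorphism $h$ of $\R^2$ that maps $G$ into $\LL$ and the vertices of $G$ into $\Z^2$.
\end{definition}

The image $h(G)$ is again a lattice graph, possibly with many more vertices. A redrawing of $G$ followed by a redrawing of $h(G)$ is a redrawing of $G$.

\begin{theorem}\label{discrete}
Every lattice graph $G$ has a redrawing into a square of side $\lesssim|G|^{1/2}$.
\end{theorem}

The following observation is the reason that redrawings behave like expanding maps.

\begin{lemma}\label{nested}
Let $C_0,\dots,C_j$ be disjoint cycles in $\LL$, each enclosing the previous one. If $x$ lies on or inside $C_0$, then the open ball $B(x,j)$ lies inside $C_j$.
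\end{lemma}

\begin{proof}
The distance $d$ from $C_0$ to $C_j$ is attained at lattice points. Join them by $d$ steps, each an edge or a diagonal of a unit square. This path meets each of the $j+1$ cycles in one of its $d+1$ vertices. Hence $d\ge j$.
\end{proof}

We also use Whitney squares. If $\Omega\subset\R^2$ is open and has finite area, these are the maximal closed dyadic squares $Q$ with $5Q\subset\Omega$. They tile $\Omega$ in a locally finite way. By maximality, $11Q\not\subset\Omega$, and the sides of two touching squares differ by a factor of at most $2$. The corners of the squares are the \emph{vertices} of the tiling, and the segments along which two squares meet are its \emph{edges}. Each square has at most eight vertices and eight edges. Disjoint edges $e,e'$ are at distance at least $\frac12\max\{|e|,|e'|\}$. For a vertex $v$, let $r_v$ be the smallest side of a square containing $v$.

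\subsection{Proof of Theorem \ref{main}}

Take the Whitney squares of $U$. Each vertex has degree $3$ or $4$. At each vertex $v$ of degree $4$, cut off the four adjacent corners to create a new face $\{x:\|x-v\|_1\le r_v/8\}$. We obtain a decomposition $X$ of $U$ into convex polygons, in which every vertex has degree $3$. Up to translation and scaling, a face and its neighbors form one of finitely many pictures.

\begin{lemma}\label{skeleton}
There is an embedding $\gamma$ of the $1$-skeleton $X^1$ into a square of side $\lesssim\area(U)^{1/2}$ such that, for every face $F$:
\begin{enumerate}
\item $\gamma(\partial F)$ is a cycle in a scaled lattice $\mu_F\LL$ with $\mu_F\sim\diam F$, and the vertices of $F$ go to vertices of this lattice;
\item $\gamma|_{\partial F}$ is positively oriented, and the open disk it bounds misses $\gamma(X^1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a small universal $\eta>0$. For each edge $e$, let $\mu_e$ be the power of $2$ in $[\eta|e|,2\eta|e|)$. Let $\mu_F$ be the least $\mu_e$ among the edges meeting $F$. An edge has only finitely many possible images in a given square. Any failure of injectivity, or of (1) or (2), is witnessed by finitely many edges. By a diagonal argument, it suffices to construct $\gamma$ on the boundaries of finitely many faces, inside a square independent of those faces.

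Let $V$ be the set of vertices of these faces, and let $\mathcal E$ be the set of edges meeting $V$. For very small $\varepsilon$, cover the $|e|/10$-neighborhoods of the edges $e\in\mathcal E$ by cells of $\varepsilon\LL$ contained in $U$. These cells have $\lesssim\varepsilon^{-2}\area(U)$ vertices. Theorem \ref{discrete}, rescaled by $\varepsilon$, gives a homeomorphism $h$ that redraws them in a fixed square of side $\lesssim\area(U)^{1/2}$. Applying Lemma \ref{nested} to the images of concentric cycles, we get
\begin{equation}\label{balls}
h(B(x,\rho))\supset B(h(x),\rho/2)\qquad\text{for }x\in e\in\mathcal E\text{ and }4\varepsilon\le\rho\le|e|/10.
\end{equation}

For each endpoint $v$ of an edge in $\mathcal E$, round $h(v)$ to a nearest vertex $v^*$ of the coarsest of the three lattices $\mu_e\LL$ with $v\in e$. For $e=uv\in\mathcal E$, choose a walk in $\mu_e\LL$ from $u^*$ to $v^*$, parametrized by $e$, that stays within $O(\mu_e)$ of $h|_e$. By \eqref{balls}, its preimage under $h$ stays within $O(\eta|e|)$ of the corresponding point of $e$. Erase loops, keeping the order of the remaining points, to obtain a simple path. Cut this path into two halves at a lattice vertex $p_e$ whose preimage is near the midpoint of $e$.

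If $\eta$ is small, paths of different edges can meet only when the edges share a vertex $v$, and then only at points whose preimages are near $v$. So the three halves at $v\in V$ form a connected graph in which the three points $p_e$ have degree one. Choose a tripod in this graph with these points as its leaves. The tripods of different vertices are disjoint apart from shared leaves. They define an embedding $\gamma$ that satisfies (1).

The arc $h^{-1}\gamma(e)$ lies within $O(\eta|e|)$ of $e$, and its endpoints are that close to the endpoints of $e$. Hence $h^{-1}\gamma(\partial F)$ winds once positively around the center of $F$, and encloses a disk in a small neighborhood of $F$. For an edge $e\not\subset\partial F$, the point $h^{-1}(p_e)$ is outside this disk, so the whole open arc $h^{-1}\gamma(e)$ is outside it. This proves (2).
\end{proof}

By (2), the open disks bounded by the curves $\gamma(\partial F)$ are pairwise disjoint. By (1), the closed disks of the faces meeting an edge $e$ cover a neighborhood of $\gamma(e)$ of width $\sim|e|$, and $\gamma(e)$ has length $\gtrsim|e|$. We now thicken $\gamma$.

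Round off the corners of the paths $\gamma(e)$. Also alter $\gamma$ near each vertex $v$, so that its image is a translate of $X^1$ in a ball of radius comparable to the local mesh. This is possible because the cyclic orders agree, by (2). Up to scaling, only finitely many local alterations are needed. So $\gamma(e)$ becomes a smooth arc of curvature $\lesssim|e|^{-1}$. For a universal $c>0$, the normal neighborhoods of width $c|e|$ are embedded, and they overlap only where the arcs are straight.

Parametrize $e$ and $\gamma(e)$ by arclength, as $e(t)$ and $\gamma_e(t)$, with positive unit normals $n_e$ and $\nu_e(t)$. Define $f_0$ to be a translation near each vertex, and along each edge put
\[
f_0\bigl(e(t)+y\,n_e\bigr)=\gamma_e(\phi(t))+y\,\nu_e(\phi(t)).
\]
Here $\phi$ is a diffeomorphism between the parameter intervals, with $\phi'\gtrsim1$ everywhere and $\phi'=1$ on the end segments. After decreasing $c$, the map $f_0$ is a smooth embedding with $|Df_0(v)|\gtrsim|v|$ at points of each face $F$ within $c\diam F$ of $\partial F$. Decrease $c$ once more, and extend $f_0$ over each face by the smooth Schoenflies theorem. The result is a smooth embedding of $U$ into a square of side $\lesssim\area(U)^{1/2}$.

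It remains to correct $f_0$ on the core $F'=\{x\in F:d(x,\partial F)\ge c\diam F\}$ of each face. Put the origin at the center of $F$. Choose a smooth convex body in the interior of $F$, with gauge function $p$, such that $p\le1-\tau$ on $F'$ for a universal $\tau>0$. Let $\kappa(x)=\lambda(p(x))\,x$ on $F$. Here $\lambda$ is smooth and nondecreasing with $\lambda'\lesssim1$, equals a constant $\lambda_F>0$ on $[0,1-\tau]$, and equals $1$ on $[1,\infty)$. These maps form a diffeomorphism $\kappa$ of $U$. It satisfies $\|D\kappa\|\lesssim1$, and $\|D\kappa\|=\lambda_F$ on $F'$. If each $\lambda_F$ is small enough, then $\|D(\kappa\circ f_0^{-1})\|\lesssim1$ everywhere. A universal multiple of $f_0\circ\kappa^{-1}$ is therefore expanding. This proves Theorem \ref{main}, assuming Theorem \ref{discrete}.

\subsection{Roadmap to prove Theorem \ref{discrete}}

We measure how far a graph of given density can be squeezed.

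\begin{definition}
For $\delta>0$, let $\Theta(\delta)$ be the least $\theta\ge\sqrt\delta$ with the following property. If a lattice graph $G$ lies in a square of side $s$ and $|G|\le\delta s^2$, then $G$ has a redrawing into a square of side $\theta s$. The \emph{loss} is $\ell(\delta)=\Theta(\delta)/\sqrt\delta$.
\end{definition}

The minimum exists because the side of a bounding square can be taken to be an integer. The function $\Theta$ is nondecreasing, and $\Theta(\delta)\le\max\{1,\sqrt\delta\}$. Viewing $G$ inside a larger square gives
\begin{equation}\label{scaling}
\Theta(\lambda^2\delta)\le\lambda\,\Theta(\delta)\qquad\text{for }\lambda\ge1.
\end{equation}
Thus $\ell$ is nonincreasing, and $1\le\ell(\delta)\le\delta^{-1/2}$ for $\delta\le1$. Theorem \ref{discrete} amounts to saying that $\ell$ is bounded. We deduce this from two propositions.

\begin{proposition}\label{start}
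$\Theta(\delta)\to0$ as $\delta\to0$.
\end{proposition}

\begin{proposition}\label{recursion}
For all $\delta_1,\delta_2\in(0,1]$,
\[
\Theta(\delta_1\delta_2)\lesssim\Theta(\delta_1)\,\Theta(\delta_2)\,\Theta\bigl(\delta_1^{1/2}+\ell(\delta_2)^{-2}\bigr).
\]
\end{proposition}

The last factor is the gain from squeezing out wasted space. In Section \ref{cutting}, we cut $G$ into pieces along well-placed walls. In Section \ref{routing}, we build the path systems that reconnect the pieces. Section \ref{final} proves the two propositions and then the theorem.

\section{Cutting along translated walls}\label{cutting}

A \emph{wall} is a line $x=t$ or $y=t$ with $t\in\Z+\frac12$.

\begin{definition}
A \emph{piece} of a lattice graph $G$ is a closed disk $D$ bounded by a polygon whose sides lie on walls. The points of $G\cap\partial D$ are its \emph{terminals}. They are midpoints of edges of $G$.
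\end{definition}

The next lemma is a local, planar version of the translation argument in \cite{Vas25}.

\begin{lemma}\label{average}
Suppose that the $1$-neighborhood of a square $S$ contains at most $N$ vertices of $G$. Any vertical or horizontal strip of width $t\ge2$ contains a wall that meets $G\cap S$ in at most $2N/t$ points.
\end{lemma}

\begin{proof}
The strip contains at least $t/2$ walls. At most $N$ edges of $G$ perpendicular to them meet $S$, and each crosses at most one of them.
\end{proof}

We apply this at the scale where $G$ first has density $\delta$. Put $\delta_0=10^{-8}$.

\begin{lemma}\label{decomposition}
Let $G$ be a nonempty lattice graph and $0<\delta\le\delta_0$. There are a finite family $\QQ$ of Whitney squares of an open set, and an orientation-preserving homeomorphism $\chi$ of $\R^2$, with the following properties.
\begin{enumerate}
\item $\sum_{Q\in\QQ}r_Q^2\lesssim|G|/\delta$. Each $Q\in\QQ$ has $r_Q\ge\delta^{-1/2}/8$ and lies in the $(|G|/\delta)^{1/2}$-neighborhood of $G$.
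\item The sets $D_Q=\chi(Q)$, for $Q\in\QQ$, are pieces whose union contains $G$. Each terminal lies on $\chi(e)$ for an open edge $e$ between two squares of $\QQ$.
\item $D_Q$ contains $\lesssim\delta r_Q^2$ vertices of $G$, and its number of terminals is $w_Q\lesssim\delta r_Q$.
\item For each integer $1\le k\le r_Q/2$, the piece $D_Q$ is tiled by $\lesssim k^2$ rectangular pieces with sides at most $2r_Q/k$. These have $\lesssim k^2\delta r_Q$ terminals in total.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Omega$ be the union of all open squares $S$ containing more than $\delta\area(S)$ vertices of $G$. Each such square has side less than $(|G|/\delta)^{1/2}$. The Vitali covering lemma gives $\area(\Omega)\lesssim|G|/\delta$. Also, $\Omega$ contains the ball $B(x,\delta^{-1/2})$ around every vertex $x$ of $G$.

Let $\QQ$ consist of the Whitney squares $Q$ of $\Omega$ for which $2Q$ meets $G$. For such $Q$, the square $11Q$ contains a point outside $\Omega$. This point is within $6.5r_Q+1$ of a vertex of $G$, so $r_Q\ge\delta^{-1/2}/8$. This proves (1). The same point shows that
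\begin{equation}\label{sparse}
100Q\text{ contains }\lesssim\delta r_Q^2\text{ vertices of }G.
\end{equation}

We now move the skeleton of the tiling. Let $v$ be a vertex of a square in $\QQ$. By Lemma \ref{average} and \eqref{sparse}, we can choose a horizontal and a vertical wall within $r_v/100$ of $v$, each meeting $G\cap B(v,10r_v)$ in $\lesssim\delta r_v$ points. Let $v'$ be their intersection. Similarly, for each edge $e$ of a square in $\QQ$, choose a wall $W_e$ perpendicular to $e$ and within $|e|/100$ of its midpoint. We require that $W_e$ meet $G$ in $\lesssim\delta|e|$ points within distance $10|e|$ of $e$. For all other vertices and edges, let $v'=v$ and let $W_e$ be the perpendicular bisector of $e$.

Replace each edge $e=uv$ by the path that runs from $u'$ parallel to $e$, then along $W_e$, and then parallel to $e$ until it reaches $v'$. This path stays within $|e|/100$ of $e$, so disjoint edges give disjoint paths. Paths with a common endpoint leave it in different directions and do not meet again. The same holds while the chosen points and lines move linearly to their new positions. This isotopy of the skeleton extends to the plane, and we let $\chi$ be its final map. For every Whitney square we have $\chi(Q)\subset2Q$. So $\chi(Q)$ misses $G$ unless $Q\in\QQ$, and (2) follows.

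For $Q\in\QQ$, the boundary of $D_Q$ lies on at most $24$ walls, each meeting $G\cap2Q$ in $\lesssim\delta r_Q$ points. With \eqref{sparse}, this gives (3). For (4), divide $2Q$ into strips of width $r_Q/k$ in each direction. In every strip, choose a wall meeting $G\cap2Q$ in $\lesssim k\delta r_Q$ points. Cut $D_Q$ along these $4k$ walls and along the walls that carry its boundary.
\end{proof}

\section{Fillings of multiplicity one}\label{routing}

\subsection{Drawings of pieces}

\begin{definition}
A \emph{drawing} of a piece $D$ is an orientation-preserving homeomorphism from $D$ onto a disk bounded by a cycle of $\LL$. It must map $G\cap D$ into $\LL$, and the vertices and terminals into $\Z^2$. The drawing is \emph{standard of size $a$} if its image is a square of side $a$ and all terminals go to the top side.
\end{definition}

\begin{definition}
A piece \emph{fits in $a\times b$} if the following holds for every lattice rectangle of width at least $a$ and height at least $b$. Every injection from the terminals to the non-corner lattice points of the top side that preserves cyclic order is realized by a drawing in this rectangle.
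\end{definition}

We use two elementary facts about collars.
\begin{enumerate}
\item[(C1)] Suppose $D$ is embedded in the interior of a larger disk, and its terminals are joined to the boundary of that disk by disjoint arcs across the annulus between them. Then the embedding can be changed near $\partial D$ to a homeomorphism onto the larger disk. The new image of $G\cap D$ is the old image together with the arcs.
\item[(C2)] An orientation-preserving homeomorphism of $\partial D$ that fixes the terminals extends to a homeomorphism of $D$ that fixes $G\cap D$.
\end{enumerate}
The first holds because the annulus is a product in which the arcs are fibers. For the second, use a collar of $\partial D$ in which $G$ is a union of fibers.

Our first lemma arranges several pieces in a row. It matters that the height depends on their number only through the wires.

\begin{lemma}\label{row}
For each $k$ there is a constant $C_k$ with the following property. Let a piece $D$ be tiled by at most $k$ pieces $D_i$, each with a standard drawing of size at most $a$. Suppose that $D$ and the $D_i$ have at most $w$ terminals in total, where $w\ge1$. Then $D$ fits in $C_k(a+w)\times(a+C_kw)$.
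\end{lemma}

\begin{proof}
We may assume that there are exactly $k$ pieces and that $a,w$ are integers. Shrink the $D_i$ slightly, so that they are disjoint and interior to $D$. Outside them, $G\cap D$ consists of at most $w$ disjoint arcs, which we call wires. The standard drawing marks a top side and two top corners on each $\partial D_i$.

Fix the target rectangle and the positions of the terminals. One gap between consecutive terminals on $\partial D$ corresponds to the gap containing the bottom of the rectangle. Choose points $p_0,p_1$ so that the counterclockwise arc from $p_0$ to $p_1$ lies in this gap. We construct a simple arc from $p_0$ to $p_1$, the \emph{spine}, that runs from left to right along the top sides of $D_1,\dots,D_k$ in turn.

The spine needs $k+1$ connecting arcs. Choose them one at a time, and c ut the surface $D\setminus\bigcup\operatorname{int}D_i$ along each. The first $k$ arcs join different boundary components, so the surface stays connected. At each stage, follow a simple path in the dual graph of the current wire segments. The new arc then crosses each segment at most once, so the number of segments at most doubles. In the end there are at most $W=2^{k+1}w$ segments and at most $W$ crossings. The spine divides the complement of the $D_i$ into an upper and a lower disk. All terminals lie on the boundary of the upper one.

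Now draw the spine as a horizontal lattice line. Hang the standard drawings below it, with their top sides on it. Leave gaps of width $W+1$ between them and at both ends, and place the crossings at lattice points inside these gaps. Draw each lower segment as three sides of a rectangle, with depth between $a+1$ and $a+W$, increasing with nesting. Draw the upper segments that have both ends on the spine in the same way, with heights at most $W$.

Every terminal of $D$ is also a terminal of some $D_i$. So the remaining segments run from the spine to the top side, joining positions $x_1<\dots<x_u$ to prescribed positions $x_1'<\dots<x_u'$, where $u\le w$. Draw the $i$th segment up, across, and up again. Place its horizontal part at height $W+u+1-i$ if $x_i'>x_i$, and at height $W+i$ otherwise. These paths are disjoint.

The segments divide the upper and lower disks into smaller disks, in the same pattern in the source and the target. So the map extends to the required drawing. It uses width at most $ka+(k+1)(W+1)$ and height at most $a+2W+w+2$.
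\end{proof}

\subsection{Linking through a redrawn lattice}

We use Menger's theorem in this form: if two vertex sets of a finite graph cannot be separated by deleting fewer than $q$ vertices, then they are joined by $q$ disjoint paths \cite{Die17}. We always take such paths to meet the two sets only at their ends.

\begin{lemma}\label{menger}
Let $Z$ be a finite graph containing $q$ disjoint cycles, and let $A,A'$ be sets of vertices. Suppose that from each of $A$ and $A'$ there start $q$ disjoint paths, each meeting all the cycles. Then $Z$ contains $q$ disjoint paths from $A$ to $A'$.
\end{lemma}

\begin{proof}
A set of fewer than $q$ vertices misses one of the cycles and one path from each family. Their union connects $A$ to $A'$.
\end{proof}

The first application brings the terminals of a squeezed piece back to the outside.

\begin{lemma}\label{extract}
Let $R$ be a rectangular piece with sides at most $r$, containing $N$ vertices and having $w$ terminals. If $N+wr\le\delta r^2$ and $\delta r^2\ge1$, then $R$ has a standard drawing of size $\lesssim\Theta(\delta)r$.
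\end{lemma}

\begin{proof}
Note that $w\le4r$. For $1\le j\le2w$, let $C_j$ be the boundary of the $(j-\frac12)$-neighborhood of $R$. Extend the edge through each terminal straight outward to $C_{2w}$. These $w$ rays are disjoint. Together with the cycles and $G\cap R$, they form a lattice graph with $\lesssim\delta r^2$ vertices, lying in a square of side $\lesssim r$. By \eqref{scaling}, this graph has a redrawing $h$ into a lattice square $S$ of side $\lesssim\Theta(\delta)r$. Let $S'$ be the $1$-neighborhood of $S$. Its side is also $\lesssim\Theta(\delta)r$, since $\Theta(\delta)r\ge1$.

If $w=0$, use (C1) to enlarge $h(R)$ to a big square. Then compress that square onto $S'$, keeping $S$ fixed.

Suppose $w\ge1$. Let $Z$ be the part of $\LL\cap S$ lying on or outside $h(C_1)$. Let $A$ be the set of $w$ points where the images of the rays meet $h(C_1)$, and let $A'$ be the set of vertices on the top side of $S$. We use the cycles $h(C_{w+1}),\dots,h(C_{2w})$. The images of the rays give $w$ disjoint paths from $A$ that meet all of them. By Lemma \ref{nested}, $h(C_{w+1})$ encloses an open ball of radius $w$. So $w$ vertical lattice lines meet it. Following these lines down from $A'$ until they first meet $h(C_{w+1})$ gives the second family.

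Lemma \ref{menger} joins $A$ to $A'$ by $w$ disjoint paths in $Z$. Prolong each by one edge to the top of $S'$, and apply (C1) to $h|_R$.
\end{proof}

The second application finds an undistorted rectangle inside a distorted square and connects it to the boundary.

\begin{lemma}\label{host}
Let $m\ge16$ be a power of $2$, and let $B$ be a lattice square of side $2m$ with center $c$. Let $A$ be a set of $q\le m/8$ lattice points on $\partial B$, each at distance at least $m/4$ from the corners. Let $h$ be a redrawing of $\LL\cap B$. Suppose that the image of some edge at $c$ contains a straight lattice segment $J$ of length $a\ge0$.

Then the interior of $h(B)$ contains a lattice rectangle $P$ with sides $a+m/2$ and $m/2$. Moreover, $h(A)$ is joined to one side of $P$, of length $a+m/2$, by $q$ disjoint lattice paths. These paths avoid the corners of $P$, and their interiors lie in the open annulus between $P$ and $h(\partial B)$.
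\end{lemma}

\begin{proof}
Let $C_j=\partial B(c,j)$, and let $P$ be the closed $m/4$-neighborhood of $J$. Rotating the target, we may assume that $J$ is horizontal. The segment $J$ lies on or inside $h(C_1)$. By Lemma \ref{nested}, the closed $1$-neighborhood of $P$ lies inside $h(C_{m/2})$.

Let $Z$ consist of the lattice vertices and edges that lie on or inside $h(C_{m-1})$ and are disjoint from $P$. It contains the $q$ cycles $h(C_{m-q}),\dots,h(C_{m-1})$. From each point of $A$, draw the segment perpendicular to $\partial B$ as far as $C_{m-q}$. These segments are disjoint. Their images, with the first edge of each segment omitted, form one family of paths meeting all $q$ cycles. For the other family, take $q$ lattice points just above the interior of the top side of $P$, and go straight up to the first intersection with $h(C_{m-1})$.

Apply Lemma \ref{menger} to the starting points of the two families. Extend the resulting paths by the images of the omitted edges at one end, and by one edge down to $P$ at the other.
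\end{proof}

\subsection{Making room in one direction}

The following is a weighted lattice version of the covering argument of \cite{ACP05}.

\begin{lemma}\label{seams}
Let $c_1,\dots,c_n$ be distinct lattice points interior to a lattice square $S$ of side $s$. Let $a_1,\dots,a_n$ be positive integers with $\sum a_i^2\le s^2$. There are a redrawing $h_1$ of $\LL\cap S$ into a lattice square $S_1$, and a redrawing $h_2$ of $\LL\cap S_1$ into a square of side $10s$, with the following property. For each $i$, one of the maps $h_1$ and $h_2h_1$ sends some edge at $c_i$ to a path containing a straight lattice segment of length $a_i$.
\end{lemma}

\begin{proof}
Take $S=[0,s]^2$. Order the points by $(x,y)\preceq(x',y')$ if $x'-x\ge|y'-y|$, and give $c_i$ the weight $a_i$. We select chains one at a time. Call $c_i$ \emph{served} once it belongs to $a_i$ selected chains. As long as there is a chain of unserved points of total weight at least $s$, select it; repetitions are allowed. The selected chains have total weight at most $\sum a_i^2\le s^2$. So the process stops after at most $s$ chains.

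For each point $c_i$ that remains unserved, let $H_i<s$ be the largest weight of a chain of unserved points ending at $c_i$. For $t=1,\dots,s$, the set $\{c_i:H_i-a_i<t\le H_i\}$ is an antichain. Each unserved $c_i$ lies in exactly $a_i$ of these antichains.

Each selected chain lies on the graph of a $1$-Lipschitz function $\lambda_t:\Z\to\Z$. Put
\[
Y(x,y)=y+\#\{t:\lambda_t(x)<y\},\qquad h_1(x,y)=(2x,2Y(x,y)).
\]
The Lipschitz condition gives
\begin{equation}\label{interlace}
Y(x',y')-Y(x,y)\ge y'-y\qquad\text{whenever }y'-y\ge|x'-x|.
\end{equation}
Map vertical edges to vertical segments. Map the edge from $(x,y)$ to $(x+1,y)$ to the path that takes one step right, moves vertically in column $2x+1$, and takes another step right. By \eqref{interlace}, these paths use disjoint ranges of heights as $y$ varies. So $h_1$ embeds the grid, and it extends over the cells and the exterior to a redrawing into $S_1=[0,4s]^2$. If $c_i$ is served, the edge above it becomes a segment of length greater than $a_i$.

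By \eqref{interlace}, $h_1$ maps antichains to antichains. Hence the image of each of our $s$ antichains lies on the graph of a $1$-Lipschitz function of the vertical coordinate. Use these functions to construct $h_2$ in the same way, with the axes exchanged. If $c_i$ is unserved, $h_2$ maps the unit edge to the right of $h_1(c_i)$ to a segment of length greater than $a_i$. This unit edge is part of the $h_1$-image of an edge at $c_i$.
\end{proof}

\section{Proof of Theorem \ref{discrete}}\label{final}

Both propositions use the following setup. Let $G$ be a nonempty lattice graph in a square of side $s$, with
\[
|G|\le\delta_1\delta_2s^2,\qquad\delta_1\le\delta_0,\qquad\delta_2\le1.
\]
Apply Lemma \ref{decomposition} with $\delta=\delta_1$. Let $\sigma$ be an integer power of $2$, and let $K\ge1$ be an integer. For $Q\in\QQ$, define the \emph{block} $B_Q=\{\sigma x:x\in Q\}$, and put $m_Q=\sigma r_Q/2$. We will choose the parameters so that
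\begin{equation}\label{capacity}
m_Q\ge16\quad\text{and}\quad Kw_Q\le m_Q/8\qquad\text{for all }Q\in\QQ.
\end{equation}
The blocks are then lattice squares. By Lemma \ref{decomposition}(1), the lattice graph $\Gamma=\LL\cap\bigcup B_Q$ lies in a square of side $3\sigma s$, and
\begin{equation}\label{coarse}
|\Gamma|\lesssim\sum_Qm_Q^2\lesssim\delta_2(\sigma s)^2.
\end{equation}

Let $e$ be an edge between two squares of $\QQ$. To each terminal on $\chi(e)$, assign $K$ consecutive lattice points in the middle third of the corresponding edge between blocks. We call them its \emph{candidates}. By \eqref{capacity}, the groups of candidates can be chosen disjoint and in the same order as the terminals. The candidates on $\partial B_Q$ satisfy the hypotheses on the set $A$ in Lemma \ref{host}.

\begin{lemma}\label{assemble}
Select one candidate for each terminal, and let $h$ be a redrawing of $\Gamma$. Suppose that every $D_Q$ has a drawing onto $h(B_Q)$ that sends each terminal to the $h$-image of its selected candidate. Then some redrawing of $G$ agrees with these drawings on $G$.
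\end{lemma}

\begin{proof}
Adjust $\sigma\chi^{-1}$ along the edges of the tiling. This gives a homeomorphism $\psi$ of the plane that takes each $D_Q$ to $B_Q$ and each terminal to its selected candidate. By (C2), we may assume that the drawing of $D_Q$ agrees with $h\psi$ on $\partial D_Q$. Use the drawings on the pieces, and $h\psi$ elsewhere.
\end{proof}

\begin{proof}[Proof of Proposition \ref{start}]
Fix an integer $k\ge1$. We find $\delta_1\le k^{-2}$ and $\delta_2$, depending only on $k$, such that $\Theta(\delta_1\delta_2)\lesssim1/k$.

We have $r_Q\ge\delta_1^{-1/2}/8$, so for small $\delta_1$ we may apply Lemma \ref{decomposition}(4) with this $k$. A rectangular piece with sides at most $r$ has at most $r^2$ vertices and $4r$ terminals. So Lemma \ref{extract}, with $r=2r_Q/k$ and $\delta=5$, gives each rectangle in $D_Q$ a standard drawing of size $\lesssim r_Q/k$. Now apply Lemma \ref{row} with $w\lesssim1+k^2\delta_1r_Q$. Its constant depends only on $k$, and $w/r_Q\to0$ uniformly as $\delta_1\to0$. Hence, for small $\delta_1$,
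\[
D_Q\text{ fits in }(L_kr_Q/k)\times(Cr_Q/k),
\]
where $C\ge1$ is universal and $L_k$ is an integer depending only on $k$.

Take $K=1$, and choose $\sigma$ with $4C/k\le\sigma<8C/k$. Then $m_Q/2\ge Cr_Q/k$, and \eqref{capacity} holds for small $\delta_1$. Put $a_Q=L_km_Q$. By \eqref{coarse}, we have $\sum a_Q^2\le(\sigma s)^2$ if $\delta_2$ is small in terms of $k$. Apply Lemma \ref{seams} to the centers of the blocks, with weights $a_Q$, in a lattice square of side $\sim\sigma s$ that contains all the blocks and has side at least $\sigma s$.

For each $Q$, Lemma \ref{host} applies with $a=a_Q$ to one of $h_1$ and $h_2h_1$. The piece $D_Q$ fits in the resulting rectangle $P$. Disjoint paths across an annulus preserve cyclic order, so we can draw $D_Q$ in $P$ with each terminal at the end of its path. By (C1), we obtain a drawing onto $h_1(B_Q)$ or $h_2h_1(B_Q)$. In the first case, compose it with $h_2$. Lemma \ref{assemble}, with $h=h_2h_1$, now redraws $G$ in a square of side $\lesssim\sigma s\lesssim s/k$.
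\end{proof}

\begin{proof}[Proof of Proposition \ref{recursion}]
If $\delta_1>\delta_0$, the first and third factors on the right are $\gtrsim1$, and the claim follows from monotonicity. In all cases the right side is at least $\sqrt{\delta_1}\,\Theta(\delta_2)/\ell(\delta_2)=\sqrt{\delta_1\delta_2}$. So it remains to redraw a graph $G$ as in the setup. Write $\theta_i=\Theta(\delta_i)$.

\emph{Step 1: squeeze the pieces.} Use Lemma \ref{decomposition}(4) with $k=1$. Each $D_Q$ is tiled by boundedly many rectangles, each with $\lesssim\delta_1r_Q^2$ vertices and $\lesssim\delta_1r_Q$ terminals. By Lemma \ref{extract} and \eqref{scaling}, they have standard drawings of size $\lesssim\theta_1r_Q$. Since $\theta_1\ge\delta_1^{1/2}$, we have $1+\delta_1r_Q\lesssim\theta_1r_Q$. So Lemma \ref{row} shows that $D_Q$ fits in a square of side $\lesssim\theta_1r_Q$.

Let $K=\lceil\delta_1^{-1/2}\rceil$. Then $Kw_Q\lesssim\delta_1^{1/2}r_Q\le\theta_1r_Q$. We can therefore choose $\sigma\sim\theta_1$ so that \eqref{capacity} holds and each $D_Q$ fits in $(m_Q/2)\times(m_Q/2)$.

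\emph{Step 2: squeeze the blocks.} By \eqref{coarse}, there is $s'\sim\theta_1s$ such that $\Gamma$ lies in a square of side $s'$ and $|\Gamma|\le\delta_2s'^2$. So $\Gamma$ has a redrawing $h$ into a square $S$ of side
\[
s_1=\theta_2s'\sim\theta_1\theta_2s.
\]
Note that $s_1\ge\sqrt{\delta_2}\,s'\ge1$. The disks $h(B_Q)$ lie in $S$ and have disjoint interiors.

\emph{Step 3: select short wires.} Apply Lemma \ref{host} with $a=0$ to every block. We obtain a square $P_Q\subset h(B_Q)$ of side $m_Q/2$, and disjoint paths that join it to the images of all candidates on $\partial B_Q$. Over all blocks, no two of these paths share an edge. So their total length is $\lesssim s_1^2$.

Each candidate has two paths, one in each adjacent block. For each terminal, select the candidate whose two paths have the least total length. The selected paths have total length
\[
\lesssim s_1^2/K\le\delta_1^{1/2}s_1^2.
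\]
Draw $D_Q$ in $P_Q$, with each terminal at the end of its selected path. By (C1) and Lemma \ref{assemble}, $G$ has a redrawing whose image $G'$ lies in the union of the squares $P_Q$ and the selected paths. By \eqref{coarse}, the squares $P_Q$ contain $\lesssim\delta_2s'^2=\ell(\delta_2)^{-2}s_1^2$ lattice points. Therefore
\[
|G'|\lesssim\bigl(\delta_1^{1/2}+\ell(\delta_2)^{-2}\bigr)s_1^2.
\]

\emph{Step 4: squeeze again.} The graph $G'$ lies in $S$. By \eqref{scaling}, it has a redrawing into a square of side $\lesssim\Theta\bigl(\delta_1^{1/2}+\ell(\delta_2)^{-2}\bigr)s_1$. Composing the two redrawings proves the proposition.
\end{proof}

We can now finish the proof of Theorem \ref{discrete}. The last factor in Proposition \ref{recursion} is at most $\sqrt2$. So $\Theta(\delta_1\delta_2)\le C\Theta(\delta_1)\Theta(\delta_2)$ for a universal $C$. By Proposition \ref{start}, there is $\delta_*<1$ with $C\Theta(\delta_*)\le1/2$. Induction gives $\Theta(\delta_*^j)\le2^{-j}$. By monotonicity, there is a universal $\beta\in(0,\frac12]$ such that
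\[
\Theta(\delta)\lesssim\delta^\beta\qquad\text{for }0<\delta\le2.
\]
Insert this bound in the last factor of Proposition \ref{recursion}, and divide by $\sqrt{\delta_1\delta_2}$. For a universal $A\ge1$, we get
\begin{equation}\label{loss}
\ell(\delta_1\delta_2)\le A\,\ell(\delta_1)\max\bigl\{\delta_1^{\beta/2}\ell(\delta_2),\ \ell(\delta_2)^{1-2\beta}\bigr\}.
\end{equation}

We use \eqref{loss} twice. First take $\delta_1=\delta_2=\delta$. Since $\delta^{1/2}\le\ell(\delta)^{-1}\le1$, we obtain
\[
\ell(\delta^2)\le A\,\ell(\delta)^{2-\beta}.
\]
It follows that $\log\ell(2^{-2^j})\lesssim(2-\beta)^j=o(2^j)$. So we can fix a universal $\delta_1<1$ with
\[
A\,\ell(\delta_1)\,\delta_1^{\beta/2}\le1.
\]

Second, put $L=\delta_1^{-1/4}$, so that $L^{1-2\beta}=\delta_1^{\beta/2}L$. If $\ell(\delta_2)\le L$, then \eqref{loss} gives
\[
\ell(\delta_1\delta_2)\le A\,\ell(\delta_1)\,\delta_1^{\beta/2}L\le L.
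\]
Starting from $\ell(1)=1$, we conclude that $\ell(\delta_1^j)\le L$ for all $j$. Since $\ell$ is nonincreasing, $\ell\le L$ everywhere.

Finally, let $G$ be any nonempty lattice graph. Choose a square of side $s>0$ containing it, and put $\delta=|G|/s^2$. Then $G$ has a redrawing into a square of side $\Theta(\delta)s\le L|G|^{1/2}$. This proves Theorem \ref{discrete}, and with it Theorem \ref{main}.

\appendix

\section{Further remarks}

\subsection{Wire length and layout area}\label{layouts}

A \emph{layout} of a graph of maximum degree at most four places its vertices at distinct points of $\Z^2$ and its edges along edge-disjoint lattice paths. The paths may cross each other, but may not pass through other vertices. The \emph{area} of the layout is the number of lattice points in its bounding rectangle, and its \emph{wire length} is the total length of the paths. Wire length is a standard source of lower bounds for area \cite{Lei84}. Theorem \ref{discrete} shows that this method never loses more than a constant factor.

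\begin{corollary}
Let $H$ be a finite graph of maximum degree at most four, without isolated vertices. The least area of a layout of $H$ and the least wire length of a layout of $H$ agree up to a universal constant factor. The same holds for layouts without crossings.
\end{corollary}

\begin{proof}
The wire length of a layout is at most twice its area. Conversely, a layout of wire length $W$ traces out a lattice graph with at most $2W$ vertices. Theorem \ref{discrete} carries it to a layout of area $\lesssim W$ with the same pattern of crossings.
\end{proof}

\subsection{Higher dimensions}\label{higher}

The averaging in Lemma \ref{average} and the numerical argument at the end of Section \ref{final} have analogues in every dimension. The routing lemmas do not carry over directly. In the plane, a wall meets the sponge in a one-dimensional set, which is described by its size and an ordering. In $\R^3$, the intersection with a wall is itself a planar sponge, and the squeezings of adjacent walls must be compatible along their common edges. We have not carried this out, and we leave the following case of Question \ref{sponge} open.

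\begin{question}
Does every open set $U\subset\R^3$ of volume $V$ have an expanding embedding into a cube of side $\lesssim V^{1/3}$?
\end{question}

\end{document}
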